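\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}

\DeclareMathOperator{\SCSP}{SCSP}
\DeclareMathOperator{\Surj}{SurjHom}
\DeclareMathOperator{\Sort}{SortSurj}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Span}{span}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\NP}{\mathbf{NP}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\tok}{\mathsf{tok}}
\newcommand{\lft}{\mathsf{left}}
\newcommand{\rgt}{\mathsf{right}}
\newcommand{\nxt}{\mathsf{next}}
\newcommand{\drp}{\mathsf{drop}}
\newcommand{\ini}{\mathsf{init}}
\newcommand{\inc}{\mathsf{inc}}
\newcommand{\dec}{\mathsf{dec}}
\newcommand{\zero}{\mathsf{zero}}
\newcommand{\skp}{\mathsf{skip}}
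\newcommand{\prob}[3]{\par\medskip\noindent\fbox{\parbox{0.95\textwidth}{\emph{#1}\\ Instance: #2\\ Question: #3}}\par\medskip}

\begin{document}

\title[Undecidability for surjective homomorphism problems]{Tractability of Surjective Homomorphism Problems is Undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The surjective homomorphism problem for a fixed finite graph $H$ asks whether an input graph maps homomorphically onto $H$. Classifying the complexity of these problems, and of surjective constraint satisfaction problems in general, is a long-standing open problem. We show that there is no effective classification unless $\PP=\NP$. From a two-counter machine we compute a reflexive graph whose surjective homomorphism problem is $\NP$-complete if the machine halts, and solvable in polynomial time if it does not.

The tractable case rests on a gap in the behaviour of instances. Either surjectivity can be achieved without activating any hard constraint, or the variables under the hard constraints range over a space of logarithmic dimension.
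\end{abstract}

\maketitle

\section{Introduction}
Every constraint satisfaction problem (CSP) over a fixed finite template is solvable in polynomial time or is $\NP$-complete. This was conjectured by Feder and Vardi~\cite{FV} and proved by Bulatov~\cite{Bul} and Zhuk~\cite{ZhukCSP}. The dividing line is a testable condition on polymorphisms, so a single algorithm can read a template and report the complexity of its CSP. For undirected graphs the test goes back to Hell and Ne\v{s}et\v{r}il~\cite{HN}.

Much less is known when a solution is required to use every element of the template; see the survey of Bodirsky, K\'ara and Martin~\cite{BKM}. The Boolean case was classified by Creignou and H\'ebrard~\cite{CH}. For graphs, there are classifications for partially reflexive trees (Golovach, Paulusma and Song~\cite{GPS}) and for targets with at most four vertices (Golovach et al.~\cite{GJMPS}), and there are results for classes of reflexive digraphs (Larose, Martin and Paulusma~\cite{LMP}). Even single targets have been difficult: the reflexive $4$-cycle was open for years before Martin and Paulusma~\cite{MP} proved it hard. Work of Vikas~\cite{Vikas} shows that a classification for reflexive graphs would have to include one for all finite CSPs; see also~\cite[\S3]{BKM}.

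On the algebraic side, Chen~\cite{Chen} gave a general hardness criterion, and he proposed that a surjective CSP always has the complexity of the corresponding CSP with constants. Zhuk~\cite{ZhukNR} refuted this with a $5$-ary relation on three elements, and showed that polymorphisms do not determine the complexity. He concluded that a description of the complexity of all surjective CSPs would need a new idea, and asked whether Chen's criterion survives for binary relations.

We prove that, if $\PP\neq\NP$, no such description can be effective, even for reflexive undirected graphs (Theorem~\ref{thm:main} and Corollary~\ref{cor:undec}). The hypothesis is necessary, since otherwise all of these problems are tractable.

Our construction is related to a device from Ham's gap theorems~\cite[\S6]{Ham}. There a hard relation is enlarged by constant tuples, and two distinguished variables act as a switch: a nontrivial solution must separate them, and doing so turns on the hard relation. Ham also views an instance through its map into a power of the template, with one coordinate for each solution. Our proof has analogues of both ideas, but we let the solution choose \emph{where} the switch sits. An instance can then be difficult only if every position of the switch turns something on, and we arrange that anything which can be turned on brings further variables with it. So the variables of a difficult instance, regarded as vectors indexed by solutions, satisfy a closure condition. We make this condition simulate a counter machine. If the machine halts, the condition can be met with polynomially many variables. If it does not, the condition forces the instance to list an entire vector space, and exhaustive search becomes efficient.

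The closest earlier argument is the algorithm in Zhuk's counterexample, where an instance also has a trivial surjective solution unless it has a special form. Tractability caused by the exponential size of hard gadgets appears for quantified constraints in Zhuk and Martin~\cite{ZM}. Our simulation of counters makes errors, and we absorb them by the restarting technique that Mayr~\cite{Mayr} used for lossy counter machines. The passage to reflexive graphs uses pendant paths in the manner of~\cite{BKM,Vikas}. The proof of Theorem~\ref{thm:main} needs no outside result other than the $\NP$-completeness of graph $3$-colouring.

\subsection{Organisation of article}
Section~\ref{sec:problems} defines the problems and Section~\ref{sec:background} recalls two-counter machines. The main results are stated in Section~\ref{sec:main}. Section~\ref{sec:template} turns a machine into an automaton and then into a many-sorted template. Sections~\ref{sec:hard} and~\ref{sec:easy} treat this template in the halting and non-halting cases. Section~\ref{sec:graphs} transfers both results to reflexive graphs, and Section~\ref{sec:conclusion} lists what remains open.

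\section{Surjective and sorted homomorphism problems}\label{sec:problems}
Graphs are finite and undirected, and may have loops. A graph is \emph{reflexive} if every vertex has a loop. A homomorphism is \emph{surjective} if it is onto the vertex set. Let $\Gamma$ be a finite set of relations on a finite set $A$, and let $H$ be a graph.

\prob{Surjective constraint satisfaction problem $\SCSP(\Gamma)$.}{a finite set $V$ of variables and a set of $\Gamma$-constraints on $V$.}{is some map from $V$ onto $A$ a solution?}

\prob{Surjective homomorphism problem $\Surj(H)$.}{a graph $G$.}{is there a surjective homomorphism from $G$ to $H$?}

The second problem is the case of the first in which $\Gamma$ is a single symmetric binary relation. Both lie in $\NP$. Most of our work concerns a many-sorted version.

\begin{defn}
Let $\Sigma$ be a finite nonempty set of \emph{sorts}. A \emph{$\Sigma$-graph} is a graph in which each vertex is assigned one sort. It is a \emph{sorted template} if every sort occurs and any two vertices of the same sort, distinct or not, are adjacent.
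\end{defn}

\prob{Sorted problem $\Sort(B)$ over a sorted template $B$.}{a $\Sigma$-graph $G$.}{is there a sort-preserving surjective homomorphism from $G$ to $B$?}

\section{Background: two-counter machines}\label{sec:background}
A \emph{two-counter machine} $M$ has counters $c_1,c_2$, initially $0$, and a finite list of instructions. One instruction is ``halt''. Each of the others has one of the following forms, where $i\in\{1,2\}$ and $b,b'$ are instructions:
\begin{itemize}
\item increase $c_i$ by $1$ and go to $b$;
\item if $c_i=0$ go to $b$, and otherwise decrease $c_i$ by $1$ and go to $b'$.
\end{itemize}
The computation begins at the first instruction.

\begin{thm}[Minsky~\cite{Minsky}]\label{thm:minsky}
It is undecidable whether a given two-counter machine halts.
\end{thm}

Since halting is recursively enumerable, the set of non-halting machines is not.

\section{Main results}\label{sec:main}
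\begin{thm}\label{thm:main}
There is an algorithm that takes a two-counter machine $M$ and returns a connected reflexive graph $H_M$ with the following properties.
\begin{enumerate}[\quad\rm(1)]
\item If $M$ halts, then $\Surj(H_M)$ is $\NP$-complete.
\item If $M$ does not halt, then $\Surj(H_M)$ is solvable in polynomial time.
\end{enumerate}
\end{thm}

This theorem is unconditional. Together with Theorem~\ref{thm:minsky} it gives the following at once.

\begin{cor}\label{cor:undec}
Assume $\PP\neq\NP$. No algorithm decides, for a given reflexive graph $H$, whether $\Surj(H)$ is in $\PP$, and none decides whether it is $\NP$-complete. This remains so under the promise that one of the two alternatives holds. The same is true of $\SCSP(\Gamma)$ for finite constraint languages $\Gamma$.
\end{cor}

It is not even possible to list the tractable cases.

\begin{cor}\label{cor:re}
Assume $\PP\neq\NP$, and let $\mathcal K$ be a recursively enumerable set of graphs such that $\Surj(H)\in\PP$ for all $H\in\mathcal K$. Then there is a reflexive graph $H\notin\mathcal K$ with $\Surj(H)\in\PP$.
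\end{cor}
\begin{proof}
The machines $M$ with $H_M\in\mathcal K$ form a recursively enumerable set, and none of them halts. So some non-halting machine lies outside this set.
\end{proof}

\subsection{Algebraic criteria}
Chen's criterion, in the form of \cite[Conjecture~2]{ZhukNR}, says that $\SCSP(\Gamma)$ is tractable when $\Gamma$ has an idempotent weak near-unanimity polymorphism and is $\NP$-complete otherwise. The existence of such a polymorphism is decidable~\cite{MM,Siggers}. So, if $\PP\neq\NP$, the criterion fails for a single reflexive symmetric binary relation; compare \cite[Questions~1 and~2]{ZhukNR}.

Partial polymorphisms are the natural replacement, because equality-free conjunct-atomic definitions leave the set of solutions unchanged \cite[Lemma~6.3]{Ham}, and so give reductions between surjective problems. Corollary~\ref{cor:undec} limits this approach too: tractability cannot be characterised by any computable test on the partial polymorphisms up to a computable arity.

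\section{Transfer automata and the template}\label{sec:template}
\subsection{Transfer automata}
\begin{notation}
Let $R=\{0,1,2,3,4\}$; its elements are called \emph{registers}. For $I\subseteq R$ and an element $w$ of an abelian group $W$, let $we_I\in W^R$ have entry $w$ at the registers in $I$ and $0$ elsewhere. We write $e_i$ for $e_{\{i\}}$, and we omit $w$ when it is the integer $1$.
\end{notation}

\begin{defn}
A \emph{transfer automaton} consists of a finite set $Q$ of \emph{states}, a distinguished state $*$, a map $j\colon Q\to R$, and a set of \emph{transitions} $(q,I,Z,q')$, where $q,q'\in Q$ and $I,Z\subseteq R$ with $|I|\le 1$.

A \emph{configuration} is a pair $(q,c)\in Q\times\mathbb Z^R$, and its \emph{weight} is the sum of the entries of $c$. There is a \emph{step} from $(q,c)$ to $(q',c')$ along $(q,I,Z,q')$ if
\[
c'=c+e_{j(q)}-e_I\qquad\text{and}\qquad c'_l=0\ \text{ for all } l\in Z .
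\]
A \emph{cycle} is a nonempty sequence of consecutive steps that returns to its first configuration.
\end{defn}

Registers may be negative. A step with $|I|=1$ preserves the weight, and a step with $I=\varnothing$ increases it.

\begin{lem}\label{lem:automaton}
From a two-counter machine $M$ one can compute a transfer automaton $\mathcal A_M$ in which every state has an outgoing transition, and for which the following hold.
\begin{enumerate}[\quad\rm(1)]
\item If $M$ does not halt, then $\mathcal A_M$ has no cycle.
\item If $M$ halts, then there is a finite set $\mathcal C$ of configurations with nonnegative entries such that $\mathcal C$ contains $(*,e_0)$ and $(q,e_R)$ for all $q\in Q$, and every member of $\mathcal C$ has a step to a member of $\mathcal C$.
\end{enumerate}
\end{lem}
\begin{proof}
We first rewrite $M$ as a nondeterministic program with integer counters $c_1,\dots,c_4$. The program is a directed graph whose vertices are labelled by operations: $\inc_i$ and $\dec_i$ change $c_i$ by $1$ and $-1$, the operation $\zero_i$ blocks unless $c_i=0$, and $\skp$ does nothing.

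Take a $\skp$ vertex for each instruction of $M$. Call those of the first instruction and of ``halt'' the \emph{start} and \emph{stop} vertices. An increment instruction is joined to its successor through a vertex $\inc_i$. A conditional instruction is joined to $b$ through a vertex $\zero_i$, and to $b'$ through a subgraph whose walks, ignoring $\skp$, spell the words in
\[
\dec_i\,(\dec_i\,\inc_3)^*\,\zero_i\,(\dec_3\,\inc_i)^*\,\zero_3 .
\]
Suppose that this subgraph is entered with $c_3=0$ and $c_i\ge0$. The two tests force both loops to be run exactly $c_i-1$ times. So the subgraph can be traversed if and only if $c_i\ge 1$, its net effect is to decrease $c_i$ by $1$, and no counter becomes negative on the way. Finally, subdivide every edge by a vertex $\inc_4$.

From the start vertex with all counters $0$, the program can reach the stop vertex if and only if $M$ halts, and it then does so with nonnegative counters. Every closed walk in the program increases $c_4$.

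The states of $\mathcal A_M$ are the vertices of the program and a new state $*$. Put $j(q)=i$ if $q$ is labelled $\inc_i$, and $j(q)=0$ for all other states. For a vertex $q$, put $I(q)=\{i\}$ if it is labelled $\dec_i$, and $I(q)=\{0\}$ otherwise. Put $Z(q)=\{i\}$ if it is labelled $\zero_i$, and $Z(q)=\varnothing$ otherwise. The transitions are
\begin{enumerate}[\quad(a)]
\item $(q,I(q),Z(q),q')$ for each edge $q\to q'$, and $(\mathrm{stop},\{0\},\varnothing,*)$;
\item $(q,\varnothing,\varnothing,*)$ for each state $q$, including $*$;
\item $(*,\{i\},\varnothing,*)$ for $i=1,\dots,4$;
\item $(*,\{0\},\{1,2,3,4\},\mathrm{start})$.
\end{enumerate}
Steps of kind (a) run the program on registers $1,\dots,4$, with register $0$ making up the difference.

For (1), suppose there is a cycle. By weight, it has no step of kind (b). It cannot avoid $*$, as register $4$ would increase. It cannot remain at $*$, as steps of kind (c) increase register $0$. So it has a step of kind (d). From that step to the next visit to $*$, it runs the program from zero counters to the stop vertex. Hence $M$ halts.

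For (2), fix a run of the program that reaches the stop vertex. For all sufficiently large $w$, one step of kind (d), this run, and some steps of kind (c) form a cycle through $(*,we_0)$ with nonnegative entries. From any configuration with nonnegative entries, steps of kinds (b) and (c) lead to such a configuration $(*,we_0)$ and keep the entries nonnegative. Let $\mathcal C$ consist of one such path and cycle for each of the finitely many required configurations.
\end{proof}

\subsection{The sorted template}
Fix $M$ and the automaton $\mathcal A_M$, and let $\F$ be the field with three elements. A \emph{type} is either the symbol $\tok$ (for ``token'') or a state. Put $V_\tok=\F$, and $V_q=\F^R$ for $q\in Q$. Let
\[
D=\{(\theta,a)\mid \theta\text{ is a type and }a\in V_\theta\}.
\]
We call $\theta$ the \emph{type} and $a$ the \emph{value} of $(\theta,a)$. Let $D_0$ consist of the members of $D$ of type $\tok$, and let $D_1=D\setminus D_0$. The set $O$ of \emph{outputs} consists of the symbols
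\[
\lft,\quad \rgt,\quad \ini(f),\quad \nxt(d,f),\quad \drp(d,f)\qquad(d\in D_1,\ f\in D_0).
\]

\begin{defn}
A \emph{plan} $\kappa$ assigns to each $d\in D_1$, of type $q$ say, a transition $\kappa(d)=(q,I,Z,q')$. Under $\kappa$, the output $\nxt(d,f)$ has type $q'$, the output $\ini(f)$ has type $*$, and all other outputs have type $\tok$.

A \emph{record} for $\kappa$ is a family $\rho=(\rho_i)_{i\in D\cup O}$, with $\rho_i\in V_\theta$ when $i$ has type $\theta$, such that for all $f\in D_0$ and $d\in D_1$, with $\kappa(d)=(q,I,Z,q')$,
\begin{equation}\label{eq:record}
\begin{aligned}
\rho_{\ini(f)}&=\rho_fe_0,\\
\rho_{\nxt(d,f)}&=\rho_d+\rho_fe_{j(q)}-\rho_{\drp(d,f)}e_I,\\
(\rho_{\nxt(d,f)})_l&=0\quad\text{for all }l\in Z.
\end{aligned}
\end{equation}
\end{defn}
The records for $\kappa$ form a vector space over $\F$.

\begin{defn}\label{defn:template}
The sorted template $B_M$ has three kinds of sort.
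\begin{itemize}
\item A \emph{socket} sort $Y_d$ for each $d=(\theta,a)\in D$. It has one \emph{plain} vertex of each value in $V_\theta$, and a \emph{marker} $m_d$ of value $a$.
\item A \emph{port} sort $P_{\kappa,o}$ for each plan $\kappa$ and output $o$. Its \emph{type} $\theta$ is that of $o$ under $\kappa$. It has one \emph{plain} vertex of each value in $V_\theta$, and an \emph{idle} vertex $\bot_d$ for each $d\in D$ of type $\theta$.
\item A \emph{check} sort $C_\kappa$ for each plan $\kappa$. For each record $\rho$ it has the vertices $(\rho,d)$ for $d\in D$, and also the vertex $(\rho,\top)$ if $\rho_\lft\ne\rho_\rgt$. These have value $\rho$. It also has an \emph{idle} vertex $\bot_o$ for each $o\in O$.
\end{itemize}
Idle vertices have no value. All pairs of vertices are adjacent, loops included, except for the following.
\begin{enumerate}[\quad(N1)]
\item Let $y\in Y_d$ and $p\in P_{\kappa,o}$, where $P_{\kappa,o}$ has the type of $d$. They are not adjacent if $p=\bot_d$, or if $p$ is plain and its value differs from that of $y$.
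\item Let $y\in Y_d$ and $(\rho,x)\in C_\kappa$. They are not adjacent if $\rho_d$ differs from the value of $y$, or if $y=m_d$ and $x=d$.
\item Let $p\in P_{\kappa,o}$ be plain. It is not adjacent to $\bot_o\in C_\kappa$, nor to any $(\rho,x)\in C_\kappa$ for which $\rho_o$ differs from the value of $p$.
\end{enumerate}
\end{defn}

We use the words socket, port and check for the vertices of these sorts in an instance as well. The markers form the switch. A check that sees all of the markers must take a value with $\rho_\lft\neq\rho_\rgt$, unless it is idle. The idle vertices release any check whose outputs are not properly attached to sockets.

\section{Towards undecidability: $\NP$-hardness}\label{sec:hard}
\begin{pro}\label{pro:hard}
If $M$ halts, then $\Sort(B_M)$ is $\NP$-complete.
\end{pro}
\begin{proof}
We reduce from graph $3$-colouring, with $\F$ as the set of colours. Take $\mathcal C$ from Lemma~\ref{lem:automaton}, and for each of its members fix a step into $\mathcal C$ and the transition that this step uses.

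Let $X$ be a graph without loops. A \emph{token} is a vertex of $X$ or one of six new symbols; tokens have type $\tok$. A \emph{store} of type $q$ is a tuple $z=(q,w_0,\dots,w_4)$ of a state and five words over the tokens, such that $(q,(|w_0|,\dots,|w_4|))\in\mathcal C$. Let $\tau(z)=(q,I,Z,q')$ be the transition fixed for this configuration. Tokens and stores are called \emph{objects}. As $\mathcal C$ is a fixed finite set, there are polynomially many objects.

For a token $t$, let $\ini(t)$ be the store of type $*$ in which $w_0=t$ and the other words are empty. For a store $z$ and a token $t$, append $t$ to $w_{j(q)}$. If $I=\{i\}$, then delete the last letter of $w_i$ and call it $\drp(z,t)$; there is such a letter because the step ends in $\mathcal C$. If $I=\varnothing$, put $\drp(z,t)=t$. The resulting words and the state $q'$ form a store $\nxt(z,t)$, whose words at the registers in $Z$ are empty.

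Construct an instance $G$ as follows.
\begin{enumerate}[\quad\rm(i)]
\item For each object $x$ and each $d\in D$ of the same type, add a socket $(x,d)$ of sort $Y_d$.
\item For each object $x$ and each sort $P_{\kappa,o}$ of the same type, add a port $(x,\kappa,o)$ of that sort, adjacent to all sockets $(x,d)$.
\item Consider a family $\bar x=(x_d)_{d\in D}$ in which $x_d$ is an object of the type of $d$, and an edge $uv$ of $X$. Let $\kappa(d)=\tau(x_d)$ for $d\in D_1$. Put $x_\lft=u$, $x_\rgt=v$, $x_{\ini(f)}=\ini(x_f)$, $x_{\nxt(d,f)}=\nxt(x_d,x_f)$ and $x_{\drp(d,f)}=\drp(x_d,x_f)$. For each such $\bar x$ and $uv$, add a check $c(\bar x,uv)$ of sort $C_\kappa$, adjacent to $(x_d,d)$ for all $d\in D$ and to $(x_o,\kappa,o)$ for all $o\in O$.
\item For each port or check vertex of $B_M$, add an isolated vertex of its sort.
\end{enumerate}
This takes polynomial time, since $D$ is fixed.

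Suppose that $h\colon G\to B_M$ is a sort-preserving surjective homomorphism. By (N1), no port $(x,\kappa,o)$ has an idle image, and the images of all sockets and ports of an object $x$ have a common value $\chi(x)$. For each $d$, choose $x_d$ with $h(x_d,d)=m_d$, and let $uv$ be an edge of $X$. The image of $c(\bar x,uv)$ is not idle, by (N3), and is not of the form $(\rho,d)$, by (N2). So it is some $(\rho,\top)$, and (N3) gives $\chi(u)=\rho_\lft\ne\rho_\rgt=\chi(v)$. Thus $X$ is $3$-colourable.

Conversely, let $\chi$ be a proper colouring of $X$. Extend it by giving each colour to two of the six new tokens. For a store $z$, let $\chi(z)\in\F^R$ list the sums of the colours of the letters of its five words. For every $(\theta,a)\in D$ there are at least two objects $x$ of type $\theta$ with $\chi(x)=a$. When $\theta$ is a state, this is because $(\theta,e_R)\in\mathcal C$.

For each $d=(\theta,a)$, choose one such object $x$ and send $(x,d)$ to $m_d$. Send every other socket or port of an object $x$ to the plain vertex of value $\chi(x)$. This covers every socket sort. For a check $c(\bar x,uv)$, the family $\rho=(\chi(x_i))_{i\in D\cup O}$ satisfies~\eqref{eq:record} and has $\rho_\lft\ne\rho_\rgt$; send the check to $(\rho,\top)$. Use the isolated vertices to cover the port and check sorts. The result is a sort-preserving surjective homomorphism.
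\end{proof}

\section{Towards undecidability: the tractable case}\label{sec:easy}
We first prove that an automaton without cycles forces a closed family of vectors to be large. We then show that a difficult instance of $\Sort(B_M)$ contains such a family.

\subsection{Closed families}
\begin{defn}
Let $W$ be a finite vector space over $\F$, let $T\subseteq W\setminus\{0\}$ and let $\mathcal Z\subseteq Q\times W^R$. The pair $(T,\mathcal Z)$ is \emph{closed} if the following hold.
\begin{enumerate}[\quad(C1)]
\item For every $t\in T$ we have $(*,te_0)\in\mathcal Z$.
\item For every $t\in T$ and $(q,v)\in\mathcal Z$ with $v\ne0$, there are a transition $(q,I,Z,q')$ and an element $s\in T\cup\{0\}$ such that the vector
\[
v'=v+te_{j(q)}-se_I
\]
satisfies $(q',v')\in\mathcal Z$ and $v'_l=0$ for all $l\in Z$.
\end{enumerate}
\end{defn}

\begin{lem}\label{lem:span}
If $\mathcal A_M$ has no cycle and $(T,\mathcal Z)$ is closed, then $|\Span T|\le 5|\mathcal Z|+1$.
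\end{lem}
\begin{proof}
Let $U=\Span T$ and fix a linear projection $\pi\colon W\to U$. It suffices to show that every nonzero $g\in U$ equals $\pi(v_l)$ for some $(q,v)\in\mathcal Z$ and $l\in R$. Suppose that some $g$ does not.

Since $-t=t+t$, every $u\in U$ is a sum of elements of $T$. Let $\|u\|$ be the least number of terms needed. We measure the progress of $w\in W$ towards $g$ by the integer
\[
\varphi(w)=\|g\|-\|g-\pi(w)\| .
\]
It has three properties:
\begin{enumerate}[\quad\rm(i)]
\item $\varphi(0)=0$;
\item $\varphi(w-s)\ge\varphi(w)-1$ for all $s\in T\cup\{0\}$;
\item if $\pi(w)\ne g$, then $\varphi(w+t)\ge\varphi(w)+1$ for some $t\in T$.
\end{enumerate}
For (iii), take any term $t$ of a shortest sum for $g-\pi(w)$. For $v\in W^R$, put $\Phi(v)=(\varphi(v_l))_{l\in R}\in\mathbb Z^R$.

We build an infinite sequence of members $(q,v)$ of $\mathcal Z$ for which the configuration $(q,\Phi(v))$ has positive weight. By (iii) there is $t\in T$ with $\varphi(t)\ge1$. Begin with $(*,te_0)$, which is in $\mathcal Z$ by (C1).

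Suppose we have reached $(q,v)$. Then $v\ne0$, by (i). Our assumption on $g$ allows us to apply (iii) to $w=v_{j(q)}$. Apply (C2) with the resulting $t$, and take $(q',v')$ as the next member. By (ii) and (iii),
\begin{equation}\label{eq:gain}
\Phi(v')\ge\Phi(v)+e_{j(q)}-e_I
\end{equation}
in every coordinate. This includes the case $I=\{j(q)\}$, where we add $t$ first and then subtract $s$. As $|I|\le1$, the weight does not decrease, and it increases if~\eqref{eq:gain} is strict in any coordinate.

Since $\mathcal Z$ is finite, some member occurs twice. Between the two occurrences the weight is constant, so~\eqref{eq:gain} is an equality at each move. By (i), we also have $\Phi(v')_l=0$ for all $l\in Z$. Hence the configurations $(q,\Phi(v))$ between the two occurrences form a cycle of $\mathcal A_M$, a contradiction.
\end{proof}

\subsection{Instances as linear systems}
Let $G$ be an instance of $\Sort(B_M)$ with $n$ vertices. We describe a surjective homomorphism by choosing one preimage for each vertex of $B_M$, and we treat the markers separately.

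A \emph{frame} is an injective sort-preserving map $\omega$ from the non-marker vertices of $B_M$ to $G$. We say that $\omega(b)$ is \emph{pinned} to $b$. Relative to a frame, the following vertices of $G$ are \emph{live}:
\begin{itemize}
\item every socket;
\item every port or check that is pinned to a vertex that is not idle;
\item every unpinned port, of type $\theta$ say, that has a neighbour of sort $Y_d$ for every $d\in D$ of type $\theta$;
\item every unpinned check, of sort $C_\kappa$ say, that has a live neighbour of sort $P_{\kappa,o}$ for every $o\in O$.
\end{itemize}
The frame is \emph{sound} if no port pinned to $\bot_d$ has a neighbour of sort $Y_d$, and no check of sort $C_\kappa$ pinned to $\bot_o$ has a live neighbour of sort $P_{\kappa,o}$.

Let $L(\omega)$ be the following system of linear equations over $\F$. It has an unknown $\lambda(x)$ for each live vertex $x$. This ranges over the appropriate space $V_\theta$ if $x$ is a socket or port, and over the records for $\kappa$ if $x$ has sort $C_\kappa$. If $x$ is live and pinned to $b$, then $\lambda(x)$ must equal the value of $b$. For adjacent live vertices we require
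\begin{itemize}
\item $\lambda(y)=\lambda(p)$, if $y$ has sort $Y_d$ and $p$ is a port with the type of $d$;
\item $\lambda(y)=\lambda(c)_d$, if $y$ has sort $Y_d$ and $c$ is a check;
\item $\lambda(p)=\lambda(c)_o$, if $p$ has sort $P_{\kappa,o}$ and $c$ has sort $C_\kappa$.
\end{itemize}

A \emph{switch} for $\omega$ is a family $\bar y=(y_d)_{d\in D}$ in which $y_d$ is an unpinned socket of sort $Y_d$ that is not adjacent to any check pinned to a vertex of the form $(\rho,d)$. A solution $\lambda$ of $L(\omega)$ \emph{fits} $\bar y$ if $\lambda(y_d)$ is the value of $d$, for every $d\in D$. The switch \emph{triggers} a check if that check is live, unpinned and adjacent to every $y_d$.

\begin{lem}\label{lem:char}
$G$ is a YES instance if and only if there are a sound frame $\omega$, a switch $\bar y$ for $\omega$, and a solution $\lambda$ of $L(\omega)$ fitting $\bar y$, such that $\lambda(c)_\lft\neq\lambda(c)_\rgt$ for every triggered check $c$.
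\end{lem}
\begin{proof}
Let $h\colon G\to B_M$ be a sort-preserving surjective homomorphism. Choose a preimage $\omega(b)$ of each non-marker $b$ and a preimage $y_d$ of each $m_d$. No live vertex has an idle image. For unpinned ports this follows from (N1), and for unpinned checks it then follows from (N3). The same two conditions show that $\omega$ is sound, and (N2) shows that $\bar y$ is a switch. Let $\lambda(x)$ be the value of $h(x)$. By (N1)--(N3), this is a solution of $L(\omega)$, and it fits $\bar y$. By (N2), the image of a triggered check is of the form $(\rho,\top)$, so $\rho_\lft\neq\rho_\rgt$.

Conversely, suppose that $\omega$, $\bar y$ and $\lambda$ are given. Send $\omega(b)$ to $b$ and $y_d$ to $m_d$. This already covers $B_M$. Treat the remaining vertices as follows.
\begin{itemize}
\item Send a socket or live port $x$ to the plain vertex of value $\lambda(x)$.
\item Send a port that is not live to some $\bot_d$ for which it has no neighbour of sort $Y_d$.
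\item Send a check of sort $C_\kappa$ that is not live to some $\bot_o$ for which it has no live neighbour of sort $P_{\kappa,o}$.
\item Send a triggered check $c$ to $(\lambda(c),\top)$.
\item Send any other live check $c$ to $(\lambda(c),d)$, for some $d$ such that $c$ is not adjacent to $y_d$.
\end{itemize}
The vertices whose images have a value are exactly the live ones, and that value is given by $\lambda$. So the equations of $L(\omega)$ take care of the clauses of (N1)--(N3) that compare values. The clauses about idle vertices are respected by our choices and by soundness. Finally, $y_d$ is the only preimage of $m_d$, and it is not adjacent to a preimage of any $(\rho,d)$, by our choices and the definition of a switch. Hence the map is a homomorphism.
\end{proof}

Call a pair $(\omega,\bar y)$ \emph{feasible} if $\omega$ is a sound frame, $\bar y$ is a switch for it, and some solution of $L(\omega)$ fits $\bar y$. Call a feasible pair \emph{free} if it triggers no check. There are at most $n^{|B_M|}$ pairs, and Gaussian elimination decides in polynomial time whether a pair is feasible. By Lemma~\ref{lem:char}, an instance with a free pair is a YES instance.

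\subsection{The gap}
\begin{lem}[Gap Lemma]\label{lem:gap}
Assume that $M$ does not halt and that $G$ has no free pair. Given a feasible pair $(\omega,\bar y)$, one can find in polynomial time live ports $p_1,\dots,p_r$ of type $\tok$, with $3^r\le 5n+1$, that have the following property. For solutions $\lambda$ of $L(\omega)$, the values $\lambda(p_1),\dots,\lambda(p_r)$ determine $\lambda(c)_\lft$ and $\lambda(c)_\rgt$ for every live unpinned check $c$.
\end{lem}
\begin{proof}
Let $S$ be the vector space of differences of solutions of $L(\omega)$, and let $W$ be its dual. For a live vertex $x$, let $\hat x$ be the linear map $\sigma\mapsto\sigma(x)$ on $S$. We regard $\hat x$ as an element of $W$ if $x$ is a socket or port of type $\tok$, and of $W^R$ if its type is a state; here a socket of sort $Y_d$ has the type of $d$. For a live check $c$, the components $\hat c_i$ are regarded in the same way. These vectors satisfy~\eqref{eq:record} and the equations of $L(\omega)$ for adjacent vertices, and $\hat x=0$ whenever $x$ is live and pinned. Put
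\begin{align*}
T&=\{\hat p\mid p\text{ is a live port of type }\tok\}\setminus\{0\},\\
\mathcal Z&=\{(q,\hat p)\mid p\text{ is a live port of type }q\in Q\}.
\end{align*}
We show that $(T,\mathcal Z)$ is closed.

Fix a solution $\lambda_0$ that fits $\bar y$. Let $p$ be a live port of type $\theta$ with $\hat p\ne0$, and let $d=(\theta,\lambda_0(p))$. Since $p$ is unpinned, it has a neighbour $y$ of sort $Y_d$. Then $\hat y=\hat p\ne0$, so $y$ is neither pinned nor adjacent to a live pinned check. Also $\lambda_0(y)=\lambda_0(p)$ is the value of $d$. Thus, if we replace $y_d$ by $y$, we still have a switch that $\lambda_0$ fits. We call this \emph{moving the switch to $p$}. It can be done simultaneously for one port of type $\tok$ and one port of another type, as different coordinates are affected.

Let $t\in T$, and move the switch to a port $p$ of type $\tok$ with $\hat p=t$. Let $f\in D_0$ be the affected coordinate. The new pair is feasible, and by hypothesis it is not free. So it triggers a check $c$, and $\hat c_f=t$. Being live and unpinned, $c$ has a live port at each output. The one at $\ini(f)$ has type $*$ and vector $te_0$, by~\eqref{eq:record}. This proves (C1).

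Now let $(q,v)\in\mathcal Z$ with $v\ne0$. Move the switch both to $p$ and to a port of type $q$ with vector $v$, and let $d\in D_1$ be the second affected coordinate. Again some check $c$ is triggered, say of sort $C_\kappa$, and we have $\hat c_f=t$ and $\hat c_d=v$. Let $\kappa(d)=(q,I,Z,q')$. The live ports of $c$ at $\drp(d,f)$ and $\nxt(d,f)$ show that $s=\hat c_{\drp(d,f)}$ lies in $T\cup\{0\}$, and that $v'=\hat c_{\nxt(d,f)}$ satisfies $(q',v')\in\mathcal Z$. Together with~\eqref{eq:record}, this proves (C2).

By Lemmas~\ref{lem:automaton} and~\ref{lem:span}, we have $|\Span T|\le5n+1$. Use Gaussian elimination to choose live ports $p_1,\dots,p_r$ of type $\tok$ whose vectors form a basis of $\Span T$. If two solutions agree on these ports, then every member of $T$ vanishes on their difference. For every live unpinned check $c$, the vectors $\hat c_\lft$ and $\hat c_\rgt$ lie in $T\cup\{0\}$, so the result follows.
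\end{proof}

\begin{pro}\label{pro:easy}
If $M$ does not halt, then $\Sort(B_M)$ is solvable in polynomial time.
\end{pro}
\begin{proof}
List the feasible pairs, and accept if one of them is free. Otherwise consider each feasible pair $(\omega,\bar y)$ in turn, with the ports $p_1,\dots,p_r$ of Lemma~\ref{lem:gap}. For each of the at most $5n+1$ assignments of values to these ports, look for a solution $\lambda$ of $L(\omega)$ that fits $\bar y$ and takes these values. This is a linear problem. If a solution is found, test whether $\lambda(c)_\lft\neq\lambda(c)_\rgt$ for all triggered checks $c$. By Lemma~\ref{lem:gap}, the outcome does not depend on which solution was found. Accept if and only if some test succeeds. The answer is correct by Lemma~\ref{lem:char}.
\end{proof}

\section{From sorted templates to reflexive graphs}\label{sec:graphs}
The construction in this section applies to every sorted template. Let $\Sigma=\{1,\dots,s\}$, and let $X$ be a $\Sigma$-graph in which every sort occurs. Write $X_\sigma$ for its set of vertices of sort $\sigma$.

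\begin{defn}
A \emph{tail} of length $\ell$ on a set of vertices, its \emph{base}, is a path on new vertices $u_1,\dots,u_\ell$ in which $u_1$ is also joined to every vertex of the base. The \emph{height} of $u_i$ is $i$, and base vertices have height $0$. The connected reflexive graph $X^+$ is obtained from $X$ by adding
\begin{itemize}
\item a \emph{hub}, adjacent to every vertex of $X$;
\item for each $\sigma\in\Sigma$, a tail of length $\sigma$ on $X_\sigma$, called \emph{tail $\sigma$};
\item two \emph{long tails} of length $s+2$ on the hub;
\item a loop at every vertex.
\end{itemize}
\end{defn}

\begin{pro}\label{pro:graphs}
Let $B$ be a sorted template.
\begin{enumerate}[\quad\rm(1)]
\item There is a polynomial-time Karp reduction from $\Sort(B)$ to $\Surj(B^+)$.
\item There is a polynomial-time Turing reduction from $\Surj(B^+)$ to $\Sort(B)$.
\end{enumerate}
\end{pro}
\begin{proof}
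(1): Let $G$ be a $\Sigma$-graph. If some sort is missing, then $G$ is a NO instance and we output a one-vertex graph. Otherwise we output $G^+$. A sort-preserving surjective homomorphism $G\to B$ clearly extends to a surjective homomorphism $G^+\to B^+$.

Conversely, let $h\colon G^+\to B^+$ be a surjective homomorphism. It does not increase distances, and when it preserves the distance between two vertices, it maps shortest paths between them to shortest paths. In each graph, the ends of the long tails are the only pair at distance at least $2s+4$. So $h$ maps the hub to the hub, and the long tails onto the long tails.

We show by descending induction on $\sigma$ that $h$ maps tail $\sigma$ onto tail $\sigma$ and $G_\sigma$ into $B_\sigma$. The end of tail $\sigma$ in $B^+$ is at distance $\sigma+1$ from the hub, so a preimage of it is at distance at least $\sigma+1$ from the hub. The longer tails of $G^+$ have been accounted for, so this preimage is the end of tail $\sigma$. The shortest paths from the hub to that vertex pass through each vertex of $G_\sigma$ and then along the tail, which proves the claim. It follows that $h$ restricts to a sort-preserving homomorphism $G\to B$. This is surjective, as no vertex outside $G$ is mapped into $B$.

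(2): Let $K$ be the complete reflexive graph on $\Sigma$, with one vertex of each sort. We identify the hub and tails of $K^+$ with those of $B^+$. Let $G$ be any graph, and consider an injective map $\omega$ from the vertices of $B^+$ to those of $G$. For a tail $t$ with vertices $u_1,\dots,u_\ell$ and a vertex $x$ of $G$, put
\[
\eta_t(x)=\max_{1\le i\le\ell}\bigl(i-\dist_G(x,\omega(u_i))\bigr),
\]
which may be $-\infty$. Define $\gamma\colon G\to K^+$ by the first of the following rules that applies, breaking ties in some fixed way.
\begin{itemize}
\item If $\eta_t(x)\ge1$ for a tail $t$, then $\gamma(x)$ is the vertex of height $\eta_t(x)$ on $t$.
\item If $\eta_t(x)=0$ where $t$ is tail $\sigma$, or if $x\in\omega(B_\sigma)$, then $\gamma(x)=\sigma$.
\item Otherwise $\gamma(x)$ is the hub.
\end{itemize}
Let $G_\omega$ be the subgraph induced on $\gamma^{-1}(\Sigma)$, with sorts given by $\gamma$. We claim that $G$ is a YES instance if and only if, for some $\omega$, the map $\gamma$ is a surjective homomorphism and $G_\omega$ is a YES instance of $\Sort(B)$. As there are polynomially many maps $\omega$, this will prove (2).

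Given such an $\omega$, use a solution of $G_\omega$ on its vertices, and use $\gamma$ elsewhere. A vertex of $B^+$ outside $B$ is adjacent to all of $B_\sigma$ if it is adjacent to $\sigma$ in $K^+$. So we obtain a surjective homomorphism $G\to B^+$.

Conversely, let $h\colon G\to B^+$ be a surjective homomorphism, and choose $\omega$ so that $h\circ\omega$ is the identity. Since $h$ does not increase distances,
\begin{equation}\label{eq:height}
\text{if $\eta_t(x)\ge0$, then $h(x)$ lies on $t$ or its base, at height at least $\eta_t(x)$.}
\end{equation}
The sets formed by a tail together with its base are pairwise disjoint, except that the long tails share the hub. So~\eqref{eq:height} shows that there are no ties in the definition of $\gamma$, and that $\gamma(x)$ is the vertex of height $\eta_t(x)$ on $t$ or its base whenever $\eta_t(x)\ge0$. It also shows that $\gamma(\omega(b))=\sigma$ for $b\in B_\sigma$, and that $\gamma(\omega(b))=b$ for $b$ outside $B$. Hence $\gamma$ is surjective.

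To see that $\gamma$ is a homomorphism, let $xy$ be an edge. Suppose $\gamma(x)$ lies on a tail $t$. Then $\eta_t(y)$ differs from $\eta_t(x)\ge1$ by at most $1$, so $\gamma(y)$ is adjacent to $\gamma(x)$. If neither image lies on a tail, then both lie in the reflexive clique formed by $\Sigma$ and the hub.

Finally, if $\gamma(x)=\sigma$, then $h(x)$ lies in $B_\sigma$ or on tail $\sigma$. Define $h'(x)=h(x)$ in the first case, and let $h'(x)$ be any vertex of $B_\sigma$ in the second. Let $xy$ be an edge of $G_\omega$. If $h(x)$ lies on tail $\sigma$, then $h(y)$ lies on that tail or in $B_\sigma$, so $\gamma(y)=\sigma$. Then $h'(x)$ and $h'(y)$ are both in $B_\sigma$, and so are adjacent. If neither $h(x)$ nor $h(y)$ lies on a tail, then $h'$ agrees with $h$ on the edge. So $h'\colon G_\omega\to B$ is a sort-preserving homomorphism, and it is surjective because $h'(\omega(b))=b$ for all $b\in B$.
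\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Number the sorts of $B_M$ and let $H_M=B_M^+$. This graph is computable from $M$; the set $\mathcal C$ is used only in the hardness reduction. Statement~(1) follows from Propositions~\ref{pro:hard} and~\ref{pro:graphs}(1). Statement~(2) follows from Propositions~\ref{pro:easy} and~\ref{pro:graphs}(2).
\end{proof}

\section{Conclusion}\label{sec:conclusion}
For the ordinary CSP, the boundary between tractable and hard templates can be computed. If $\PP\neq\NP$, requiring surjectivity destroys this property, already for reflexive graphs. In our examples, hardness depends on whether a closure condition can be satisfied by instances of polynomial size, and that question is as difficult as the halting problem.

Each problem $\Surj(H_M)$ is itself tractable or $\NP$-complete, so our result concerns the position of the boundary and makes no claim about intermediate complexity. It also leaves room for classifications within restricted classes. The graphs $H_M$ are very large and grow with $M$, and we have not determined whether tractability is decidable for constraint languages on a domain of fixed size. Nor have we treated bipartite targets, or the edge-surjective variant known as compaction.

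\end{document}
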